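# The Arnold–Thom K(π,1) conjecture fails for hypersurface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the discriminant complement of the plane curve singularity $y^3+x^7y+x^{10}$ is not aspherical. Asphericity also fails for the general member of every $\mu$-constant stratum of multiplicity at least 7. It fails for the general ordinary multiple point of every type that is neither simple nor simple elliptic. Along the way we answer Brieskorn's question on the constancy of the fundamental group for semi-weighted homogeneous singularities.

## 1. Introduction

Let $f:(\mathbb C^n,0)\to(\mathbb C,0)$, $n\ge2$, have an isolated singularity with Milnor number $\mu$ and Tjurina number $\tau$. Let $U(f)$ be the complement of the discriminant in a small ball in the base of the semiuniversal deformation. Put $G(f)=\pi_1U(f)$. The *Arnold–Thom conjecture* asserts that $U(f)$ is aspherical. It is distinct from the $K(\pi,1)$ conjecture for Artin groups.

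### Previous results

* The conjecture holds for simple singularities, by Brieskorn [B1] and Deligne [D].
* Allcock [A] proved it for unimodal singularities, assuming a CAT(0) conjecture on finite Coxeter arrangements.
* Its analogue for complete intersections is false, by Knörrer [K]. Chen, Huang, Qiu and Yu [CHQY] recently gave the space curves $T_7,W_8,Z_9,Z_{10}$ as counterexamples. To my knowledge, no hypersurface counterexample was known.
* Brieskorn [B2] asked in 1972 whether $G(f)$ is constant along $\mu$-constant strata. Lönne [Lö] proved this for plane curves of multiplicity at most 3.

### New results

"General" means "in a dense open subset".

**Theorem A.** *Let $f=y^3+x^7y+x^{10}$. Then $U(f)$ has the homotopy type of a CW complex of dimension at most $16$, and $G(f)$ contains $\mathbb Z^{17}$. Hence $U(f)$ is not aspherical.*

*Asphericity also fails for the cone over a general cubic surface, and for $x^3+yz^2+y^6+axy^4+bxy^5$ with $(a,b)$ small and general.*

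The last family has modality 2 and $\mu=14$. If Allcock's conjecture holds, both numbers are minimal, by Arnold's classification [AGV].

**Theorem B.** *Let $n\ge2$, $d\ge3$ and $(n,d)\ne(2,3),(2,4),(3,3)$. For a general germ $f$ of multiplicity $d$ in $n$ variables, $U(f)$ is not aspherical.*

The excluded cases are $D_4$, $\tilde E_7$ and $\tilde E_6$.

**Theorem C.** *Let $f$ be any isolated singularity of multiplicity at least $7$ in $n\ge2$ variables. For a general member $g$ of its $\mu$-constant stratum, $U(g)$ is not aspherical.*

**Theorem D.** *For semi-weighted homogeneous germs $f$ whose principal part has multiplicity at least $3$, the group $G(f)$ depends only on the weights and the weighted degree.*

By Varchenko [V], the $\mu$-constant stratum of such a germ consists of semi-weighted homogeneous germs of the same type. So Theorem D answers Brieskorn's question for these germs and their stabilizations. In contrast, the homotopy type of $U(f)$ is not constant (Remark 8).

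We do not decide the unimodal case, nor special members of a stratum such as Brieskorn–Pham polynomials.

### Method

Looijenga and Mondello [LM] study strata of abelian differentials as moduli of varieties with a prescribed divisor. Two strata become discriminant complements of simple singularities. Their groups are Artin groups, with centre given by the $\mathbb C^*$-action, and they are aspherical by Deligne's theorem.

This dictionary goes back to Pinkham [Pi], and our setting is similar. We compute $G(f)$ from the family of affine hypersurfaces with a prescribed divisor at infinity. A member with several simple singularities contributes commuting Artin groups, and the $\mathbb C^*$-action contributes one more central element. For special members of a $\mu$-constant stratum, this gives an abelian subgroup whose rank exceeds the codimension of the stratum. The subgroup persists at the general member, where that codimension bounds the homotopy dimension. Degenerations that occur only at special moduli were discovered by Pham [Ph].

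## 2. Conventions and a dimension bound

For standard facts see [AGV] and [Lo]. By finite determinacy we may take $f$ to be a polynomial. Let $P$ be a finite-dimensional space of polynomials that contains the constants and maps onto $\mathcal O/(\partial f)$. Put $f_s=f+s$.

Choose a closed Milnor ball $B$, a number $\eta>0$ and a small open ball $S\subset P$ such that, for all $s\in S$:

* $f_s$ has $\mu$ critical points in $B$, counted with multiplicity, all interior;
* their critical values $v_i(s)$ have modulus less than $\eta$;
* the levels $f_s=z$ with $|z|\le\eta$ are transverse to $\partial B$.

Put $X_s=B\cap f_s^{-1}(0)$ and
$$\prod_{i=1}^{\mu}(T+v_i(s))=\sum_j a_j(s)T^j,\qquad m(s)=\min\{j:a_j(s)\ne0\}.$$
The $a_j$ are holomorphic, and $m(s)$ is the total Milnor number of $X_s$. The discriminant is $\Delta=\{a_0=0\}$, and $S\setminus\Delta\simeq U(f)$. At a general point of $\Delta$, the fibre has one node and $a_0$ vanishes simply.

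The $\mu$-constant stratum is $\Sigma=\{m=\mu\}$. Its codimension does not depend on $P$, and each fibre over it has exactly one singular point. Adding squares of new variables to $f$ changes none of $S,\Delta,\Sigma$.

We use *openness of versality*: if $X_t$ has singularities $g_1,\dots,g_k$, then the family near $t$ is induced by a submersion onto the product of their miniversal unfoldings. In particular, the complement of $\Delta$ near $t$ is homotopy equivalent to $\prod U(g_i)$.

Write $\operatorname{hd}Y\le k$ if $Y$ has the homotopy type of a CW complex of dimension at most $k$. If such a $Y$ is aspherical, then $\pi_1Y$ has cohomological dimension at most $k$, so it contains no $\mathbb Z^{k+1}$.

**Lemma 1.** *We have $\operatorname{hd}U(f)\le\tau$. If $Z\subset\Sigma$ is analytic and $g$ is the singularity of $X_s$ for general $s\in Z$, then $\operatorname{hd}U(g)\le\operatorname{codim}_s(Z,S)$.*

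*Proof.* The complement of a hypersurface in a ball in $\mathbb C^k$ is Stein, so it has $\operatorname{hd}\le k$ by the Andreotti–Frankel theorem. This gives the first claim.

Choose a Whitney stratification of $S$ compatible with $\Delta$ and $Z$. A general $s\in Z$ lies on a stratum that is open in $Z$. By Thom–Mather local triviality, the complement of $\Delta$ near $s$ is homotopy equivalent to its complement in a small ball in a normal slice. That ball has dimension $\operatorname{codim}_s(Z,S)$. ∎

## 3. Twisted monodromy

We detect abelian subgroups by a form of Givental's twisted monodromy [G]. Let $L$ be the rank one local system of $\mathbb Q(q)$-vector spaces on $\mathbb C^*$ with monodromy $q$. The graded spaces
$$\mathcal H_s=H_*(B\setminus X_s;\,f_s^*L)$$
form a local system on $S\setminus\Delta$, hence a representation of $G(f)$. Its Euler characteristic is $1-\chi(X_s)=(-1)^n\mu$.

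The Wang sequence gives the following fact, because $qA-1$ is invertible for every rational matrix $A$.

**(W)** If $h:Y\to\mathbb C^*$ is such that $h/|h|$ is a fibre bundle with fibre of finite homotopy type, then $H_*(Y;h^*L)=0$.

Call a closed ball $B'$ in a holomorphic chart *adapted* to $h$ if $h^{-1}(0)$ is smooth along $\partial B'$ and transverse to it, and $H_*(\partial B'\setminus h^{-1}(0);h^*L)=0$. Milnor balls are adapted, by (W). A ball stays adapted under deformations of $h$ that preserve transversality.

**Lemma 2.** *Let $B_1,\dots,B_k$ be disjoint balls inside $B$, adapted to $f_t$ and containing all singular points of $X_t$. For $s\notin\Delta$ near $t$ there is a splitting of local systems*
$$\mathcal H_s=\mathcal C\oplus\bigoplus_iH_*(B_i\setminus X_s;f_s^*L),$$
*with $\mathcal C$ constant.*

*Proof.* Apply Mayer–Vietoris along the spheres $\partial B_i$, which contribute nothing. The summand $\mathcal C$ is the homology of the part outside the balls. By Ehresmann's theorem, that part forms a trivial family over a full neighbourhood of $t$. ∎

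In particular, the kernel of the representation does not depend on the choice of Milnor ball. Let $\rho(f)$ be the supremum of the ranks of free abelian subgroups of $G(f)$ that act faithfully on $\mathcal H$.

Fix positive integer weights $w=(w_i)$ and a degree $d$. Put
$$(\lambda*h)(x)=\lambda^dh(\lambda^{-w_1}x_1,\dots,\lambda^{-w_n}x_n).$$
Let $V$ be the span of the monomials of weight less than $d$. For $v\in V$ we have $\lambda*v\to0$ as $\lambda\to0$.

**Lemma 3.** *Let $f_0$ be weighted homogeneous of degree $d$ with an isolated singularity, and let $v\in V$. Suppose the singularities of $\{f_0+v=0\}$ are $g_1,\dots,g_k$, with $r=\sum\mu(g_i)<\mu(f_0)$. Then*
$$\rho(f_0)\ge1+\sum\rho(g_i).$$
*If all the $g_i$ are simple, then $\rho(f_0)\ge r+1$.*

*Proof.* Take $P\supset V$ spanned by monomials, and take $S$ invariant under $\zeta*$ for $|\zeta|=1$. The orbits of this circle action define a central element $z\in G(f_0)$. Since $f_{\zeta*s}(\zeta^wx)=\zeta^df_s(x)$, the element $z$ acts on $\mathcal H$ as the scalar $q^d$.

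After rescaling, $v\in S$. Openness of versality gives a homomorphism
$$\langle z\rangle\times\prod G(g_i)\to G(f_0).$$
Apply Lemma 2 at $v$. The summand $\mathcal C$ is nonzero, since its Euler characteristic is $(-1)^n(\mu-r)$. Suppose $z^e\gamma_1\cdots\gamma_k$ acts trivially, with $\gamma_i\in G(g_i)$. Its action on $\mathcal C$ shows that $e=0$. Then each $\gamma_i$ acts trivially on its own summand. This proves the inequality.

A simple singularity of Milnor number $\mu$ deforms to simple singularities of total Milnor number $\mu-1$: delete a vertex of its Dynkin diagram. Induction, starting from $A_1$ with $k=0$, gives $\rho\ge\mu$ for simple singularities. The last claim follows. ∎

The next lemma is needed only for Theorem C.

**Lemma 4.** *Let $\beta$ be a loop in $S$ on which $m(s)$ has constant value $j$. Suppose $a_j\circ\beta$ has nonzero winding number. Then every loop in $S\setminus\Delta$ that is uniformly close enough to $\beta$ acts nontrivially on $\mathcal H$.*

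*Proof.* For an automorphism $A$ of a graded $\mathbb Q(q)$-vector space, put $\deg A=\sum_i(-1)^i\deg_q\det A_i$. We claim that every loop $\gamma$ in $S\setminus\Delta$ satisfies
$$\deg\mathcal H(\gamma)=(-1)^n\operatorname{wind}(a_0\circ\gamma).\tag{1}$$
The group $G(f)$ is generated by meridians around nodal fibres, so Lemma 2 reduces (1) to the case of $A_1$. There $w_i=1$ and $d=2$, and the square of the meridian is $z$. It acts by $q^2$ on a space of Euler characteristic $(-1)^n$. This proves (1).

Choose $0<r<\eta$ so that all nonzero critical values along $\beta$ have modulus greater than $2r$. Let $\Omega\subset S$ be the open set where no critical value has modulus $r$. Cutting along $|f_s|=r$ and using (W) gives
$$\mathcal H=\mathcal H^-\oplus\mathcal H^+\quad\text{on }\Omega\setminus\Delta.$$
Here $\mathcal H^-$ comes from $\{0<|f_s|\le r\}$ and $\mathcal H^+$ from $\{|f_s|\ge r\}$. By Ehresmann's theorem, $\mathcal H^+$ is a local system on all of $\Omega$. Loops close to $\beta$ are homotopic in $\Omega$ to $\beta+c$, where $c>0$ is a small constant. So it suffices to show that $\deg\mathcal H^+(\beta+c)\ne0$.

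Along $\beta+c$, the only possible critical value of modulus at most $r$ is $c$. Let $D'$ be the closed disc with centre $c$ and radius $c/2$. The punctured disc $\{0<|z|\le r\}$ deformation retracts onto $D'\cup\{|z|=c/2\}$. This retraction lifts, because $f_s$ is a fibre bundle away from $c$. By (W) and excision,
$$\mathcal H^-_s\cong H_*\big(f_s^{-1}(D'),f_s^{-1}(c/2);\mathbb Q\big)\otimes\mathbb Q(q),$$
naturally along the loop. Hence $\deg\mathcal H^-(\beta+c)=0$.

Finally, $a_0(\beta+c)=c^j(a_j(\beta)+O(c))$. So (1) gives
$$\deg\mathcal H^+(\beta+c)=(-1)^n\operatorname{wind}(a_j\circ\beta)\ne0.\qquad∎$$

## 4. Proof of Theorem D

Let $f_0$ be weighted homogeneous of degree $d$, with an isolated singularity of multiplicity at least 3. For each $i$, some monomial $x_i^ax_j$ with $a\ge2$ occurs in $f_0$. Thus $2w_i<d$, and $V$ contains all polynomials of ordinary degree at most 2.

Let $V^\circ$ be the set of $v\in V$ for which $f_0+v$ has no singular zero in $\mathbb C^n$. Take $P\supset V$. Rescaling shows that $(V\cap S)\setminus\Delta\hookrightarrow V^\circ$ is a homotopy equivalence.

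**Proposition 5.** *The resulting map $\pi_1V^\circ\to G(f_0)$ is an isomorphism.*

We use the Zariski–van Kampen theorem in the following form. Let $D$ be a closed disc and $M$ a simply connected complex manifold. Let $\Gamma\subset D\times M$ be the zero set of a holomorphic family of monic polynomials whose roots all lie in the interior of $D$. Suppose the roots are distinct outside a proper analytic subset $\mathfrak B\subset M$. Then $\pi_1((D\times M)\setminus\Gamma)$ is the free group of a fibre over $M\setminus\mathfrak B$, modulo the relations $x=\beta(x)$ for $\beta\in\pi_1(M\setminus\mathfrak B)$.

*Proof.* **Step 1: plane slices.** This step follows Lönne [Lö]. Choose a linear form $\ell$ such that $f_0+b\ell$ has $\mu$ distinct critical values for small $b\ne0$. Write $s=c+b\ell+t$, with $t$ in a complement of $\langle1,\ell\rangle$. Let $\mathfrak B$ be the set of $(b,t)$ for which the $\mu$ critical values are not distinct.

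Choose a polydisc $\Pi=D_c\times D_b\times D_t\subset S$ such that all roots of $c\mapsto a_0(c,b,t)$ lie inside $D_c$, and $\mathfrak B$ misses $\partial D_b\times D_t$.

The group $\pi_1(\Pi\setminus\Delta)$ is generated by loops in any disc in the $c$-direction that contains $\mu$ distinct roots. Every small ball $S'\subset\Pi$ about $0$ contains such a disc, and $S'\setminus\Delta\simeq S\setminus\Delta$. Hence $\pi_1(\Pi\setminus\Delta)=G(f_0)$. Likewise $\pi_1((\Pi\cap V)\setminus\Delta)=\pi_1V^\circ$.

Apply Zariski–van Kampen to the reduced Weierstrass polynomial of $\mathfrak B$ in the variable $b$. For general $t$, it shows that
$$\pi_1((D_b\times\{t\})\setminus\mathfrak B)\to\pi_1((D_b\times D_t)\setminus\mathfrak B)$$
is onto. Now apply the theorem to $\Delta$, and put $\Pi_t=D_c\times D_b\times\{t\}$. For general $t$ we obtain
$$\pi_1(\Pi_t\setminus\Delta)\xrightarrow{\ \sim\ }G(f_0).\tag{2}$$

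**Step 2: the set $W=\{m\ge3\}$ meets $V$ in codimension at least 3.** The space $V$ maps onto the 2-jets at every point. Hence fibres with a singularity of corank at least 2 occur in codimension at least 4 in $V$.

Let $Z$ be a component of $W\cap V$ whose general fibre $X_v$ has only singularities of type $A_k$. At a general $v\in Z$ the configuration of singularities is locally constant along $Z$. So $T_vZ$ lies in the kernel of
$$V\to Q=\bigoplus_{p\in\operatorname{Sing}X_v}\mathcal O_p/(\partial f_v).$$
The images in $Q$ of the polynomials of degree at most $0,1,2,\dots$ increase strictly until they fill $Q$. Since $\dim Q\ge3$, the map $V\to Q$ has rank at least 3.

**Step 3: a slice inside $V$.** Outside $W$, the discriminant has the strata $A_1$, $2A_1$ and $A_2$, and is analytically trivial along each. The space $V$ is transverse to them, because it contains the affine linear functions.

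By Step 2 and Sard's theorem, for almost every $t_0\in V\cap D_t$ the slice $\Pi_{t_0}$ misses $W$ and is transverse to these strata. It meets $\Delta$ transversely along its boundary, by the choice of $\Pi$. By Thom's isotopy lemma, $\Pi_{t_0}\setminus\Delta$ is isotopic in $\Pi\setminus\Delta$ to $\Pi_t\setminus\Delta$ for all $t$ near $t_0$. So (2) holds for $t_0$.

This isomorphism factors through $\pi_1(\Pi_{t_0}\setminus\Delta)\to\pi_1V^\circ$. That map is onto, since the slice contains a generating disc. The proposition follows. ∎

The next lemma carries compact subsets of $V^\circ$ into the deformation spaces of semi-weighted homogeneous germs. Let $B_\kappa$ be the image of the closed unit ball under $x\mapsto\kappa^wx$. Put $\|x\|=\inf\{\kappa:x\in B_\kappa\}$.

**Lemma 6.** *Fix any positive weights and degree. Let $h_u$ be a continuous family of semi-weighted homogeneous functions on a neighbourhood of $0$, with principal parts $p_u$ and with $u$ in a compact metric space. Let $K\subset V$ be compact, and suppose no $p_u+v$ with $v\in K$ has a singular zero. Then for all small $\kappa$:*

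1. *each $h_u^{-1}(0)$ is smooth along $\partial B_\kappa$ and transverse to it;*
2. *no $h_u+\lambda*v$ with $v\in K$ and $0<\lambda\le\kappa$ has a singular zero in $B_\kappa$.*

*Proof.* As $\kappa\to0$, we have $\kappa^{-1}*h_u\to p_u$ uniformly on compact sets and uniformly in $u$. The set $p_u^{-1}(0)$ is transverse to the unit sphere. This gives part 1.

If part 2 fails, there are singular zeros $x_j\to0$ of $h_{u_j}+\lambda_j*v_j$ with $\lambda_j\to0$. Put $\kappa_j=\max(\lambda_j,\|x_j\|)$, apply $\kappa_j^{-1}*$, and pass to a convergent subsequence. We obtain a singular zero $x$ of some $p_u+l*v$ with $\max(l,\|x\|)=1$, where $0*v=0$. If $l>0$, this contradicts the hypothesis on $K$. If $l=0$, then $x\ne0$, although $p_u$ has an isolated singularity. ∎

The following statement contains Theorem D.

**Theorem 7.** *For the germs of Theorem D, both $G(f)$ and $\rho(f)$ depend only on $(w,d)$.*

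*Proof.* Let $P$ consist of all polynomials of degree at most $N$, with $N$ large. The principal parts with isolated singularity form a connected set, and rescaling moves any $f$ arbitrarily close to its principal part. So it suffices to treat a semi-weighted homogeneous $f$ near a given weighted homogeneous $f_0$. We show that the natural map $G(f)\to G(f_0)$ is an isomorphism. Lemma 2 then gives $\rho(f)=\rho(f_0)$.

Choose $v_0\in V$ such that $f_0+v_0$ has $\mu$ distinct critical values. Choose a bouquet of loops generating $\pi_1((v_0+\mathbb C)\cap V^\circ)$. The smooth affine variety $V^\circ$ has a compact deformation retract $K$ that contains this bouquet.

If $f$ is close enough to $f_0$, the family $f_0+\theta(f-f_0)$, $\theta\in[0,1]$, satisfies the hypothesis of Lemma 6 for $K$. Each member has Milnor number $\mu$ at $0$, so it has no other critical point in $B$. Thus for small $\lambda$ the homotopy
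$$(\theta,v)\mapsto\theta(f-f_0)+\lambda*v$$
avoids $\Delta$. At $\theta=1$ it gives a map $\iota:\pi_1K\to G(f)$. The composite of $\iota$ with $G(f)\to G(f_0)$ is the isomorphism of Proposition 5.

It remains to show that $\iota$ is onto. For all $\lambda\le1$, the polynomial $\lambda^{-1}*f$ is close to $f_0$. So $(\lambda^{-1}*f)+v_0$ has $\mu$ critical points close to those of $f_0+v_0$, with nearby critical values. The bouquet therefore still generates the group of the correspondingly punctured line.

After applying $\lambda*$, these are all the critical points of $f+\lambda*v_0$ near $0$. The rescaled bouquet thus generates the group of a disc in the $c$-direction, punctured at all $\mu$ roots. By Zariski–van Kampen, it generates $G(f)$. ∎

## 5. Proofs of Theorems A and B

### The plane curve

Give $x,y$ weights $3,10$. Then $f=y^3+x^7y+x^{10}$ has principal part $f_0=y^3+x^{10}$, of degree 30, and $\mu=18$. A basis of the Milnor algebra of $f$ is given by $x^iy^j$ with $i\le8$ and $j\le1$. We have
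$$3xf_x+10yf_y-30f=x^7y.$$
So $x^7y$ and $x^8y$ vanish in the Tjurina algebra, and $\tau\le16$. By Lemma 1, $\operatorname{hd}U(f)\le16$.

The curve
$$y^3+x^5(x-1)^5=0$$
has exactly two singular points, both of type $E_8$. Lemma 3 gives $\rho(f_0)\ge17$. By Theorem 7, $G(f)$ contains $\mathbb Z^{17}$. Hence $U(f)$ is not aspherical. (For this example, Lönne's theorem also gives $G(f)\cong G(f_0)$.)

**Remark 8.** By Deligne's theorem, each of the two subgroups $\mathbb Z^8$ is realized by a map $T^8\to U(E_8)$. Together with the circle action, these give a $\pi_1$-injective map $T^{17}\to U(f_0)$. The corresponding cover of $U(f_0)$ has $T^{17}$ as a homotopy retract, so its $H_{17}$ is nonzero. Thus $U(f_0)$ and $U(f)$ have isomorphic fundamental groups but are not homotopy equivalent.

### The family with $\mu=14$

Take $f_0=x^3+yz^2+y^6$, with weights $4,2,5$ and degree 12. In its 14-dimensional miniversal base, the plane spanned by $xy^4$ and $xy^5$ lies in $\Sigma$. By Lemma 1, its general member has $\operatorname{hd}U\le12$.

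The $D_7$ singularity $yz^2+y^6$ deforms to $2A_3$, because $A_3\sqcup A_3$ is a subdiagram of $D_7$. Adding $x^3$ gives a deformation of $f_0$, by terms of lower weight, to $2E_6$. Lemma 3 and Theorem 7 give $\rho\ge13$ throughout the family. So the general member is not aspherical.

### Proof of Theorem B

Work in the space of polynomials of degree at most $N$, with $N$ large. Let $h$ have order $d$ and a leading form with isolated singularity. The leading forms of the $\partial_ih$ are linearly independent. So near $h$, the translates of polynomials of order at least $d$ form a submanifold of codimension
$$\nu=b(n,d)-n,\qquad b(n,d)=\binom{n+d-1}{n}.$$
By Lemma 1, the general germ of multiplicity $d$ has $\operatorname{hd}U\le\nu$.

By Lemma 3 and Theorem 7, it now suffices to find one affine hypersurface of degree $d$ with the following properties. Its part at infinity is smooth, its singularities are simple, and their total Milnor number $r$ satisfies $\nu\le r<(d-1)^n$. The upper bound is evident in every example below.

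**The case $n=2$.** Any projective curve with these singularities will do, after choosing a general line at infinity.

For $d=5$, the curve $xyz(xz-y^2)=0$ has singularities $2D_6+A_1$. So $r=13=\nu$.

For $d\ge6$ we use the construction of Persson [Pe]. For $k\ge2$ put
$$C_k=x^{2k}+y^{2k}+z^{2k}-2(x^ky^k+y^kz^k+z^kx^k).$$
Away from the coordinate triangle, this curve is an étale cover of part of a smooth conic. It misses the vertices, and it meets each coordinate line in $k$ points of type $A_{k-1}$. Adding that line turns these into points of type $D_{k+2}$. This gives the following table.

| curve | $d$ | $r$ | $\nu$ | $r\ge\nu$ for |
|---|---|---|---|---|
| $zC_k$ | $2k+1$ | $3k^2$ | $2k^2+3k-1$ | $k\ge3$ |
| $yzC_k$ | $2k+2$ | $3k^2+3k+1$ | $2k^2+5k+1$ | $k\ge2$ |

**The case $n\ge3$.** Let $\Lambda(x,y)$ be a product of $d$ general affine linear forms. Take
$$\sum_{i=1}^{\lfloor n/2\rfloor}\alpha_i\Lambda(x_{2i-1},x_{2i}),$$
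and add $x_n^d$ if $n$ is odd. For general $\alpha_i$, a combination $\sum\alpha_iz_i$ of critical values $z_i$ of $\Lambda$ vanishes only if every $z_i$ does. So the singular zeros correspond to tuples of nodes of $\Lambda=0$. They have type $A_1$ for even $n$ and $A_{d-1}$ for odd $n$. Hence
$$r=\binom d2^{\lfloor n/2\rfloor}(d-1)^{n-2\lfloor n/2\rfloor}.$$

The stronger inequality $r\ge b(n,d)$ holds in these cases:

* $n=3$ and $d\ge5$, where it reads $3(d-1)^2\ge(d+1)(d+2)$;
* $n=4$ and $d\ge4$, where it reads $6d(d-1)^2\ge(d+1)(d+2)(d+3)$;
* $(n,d)=(5,4),(7,3),(8,3)$, where $(r,b)=(108,56),(54,36),(81,45)$.

It passes from $n\ge3$ to $n+2$, since
$$\frac{b(n+2,d)}{b(n,d)}=\frac{(n+d)(n+d+1)}{(n+1)(n+2)}\le\frac{(d+3)(d+4)}{20}\le\binom d2.$$

Four cases remain. For $(n,d)=(3,4),(5,3),(6,3)$ we have $(r,\nu)=(18,17),(18,16),(27,22)$. For $(4,3)$, use $\Lambda(x_1,x_2)+x_3^3+x_4^3$ instead. It has three $D_4$ points, so $r=12\ge11=\nu$. ∎

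### The cubic cone

The last example and Theorem 7 give $\rho\ge13$ for the cone over every smooth cubic surface. The Milnor algebra of such a cone has Hilbert function $1,4,6,4,1$. So the cubic terms span a subspace $Z$ of codimension 12 in the miniversal base.

By Lemma 1, the general member of $Z$ has $\operatorname{hd}U\le12$, and so is not aspherical. The map from $GL_4\times Z$ to cubic forms is a submersion at the given cubic. Hence the same holds for the general cubic form. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem C

Let $g_0=x^{10}+y^3+z_1^2+\dots+z_{n-2}^2$, with weights $3,10,15,\dots,15$ and degree 30. A germ has *type $E_{18}$* if its principal part is $g_0$ in suitable coordinates. We say that $f$ is *adjacent to $E_{18}$* if $X_s$ has such a point for arbitrarily small $s$.

**Proposition 9.** *If $f$ is adjacent to $E_{18}$, then $G(f)$ contains a free abelian group of rank $\operatorname{codim}_0(\Sigma,S)+1$.*

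*Proof.* Let $P$ consist of all polynomials of degree at most $N$, with $N$ large.

**Step 1: the $E_{18}$ locus.** Let $\mathcal Y$ be the variety of triples $(s,p,\psi)$ such that:

* $s\in P$ and $p\in\mathbb C^n$;
* $\psi:\mathbb C^n\to\mathbb C^n$ is polynomial of degree at most 30, with $\psi(p)=0$ and $d\psi(p)$ invertible;
* $f_s\circ\psi^{-1}$ has principal part $g_0$, where $\psi^{-1}$ is the local inverse.

For fixed $(p,\psi)$, the last condition is affine linear of constant rank in the 30-jet of $s$ at $p$. So $\mathcal Y$ is irreducible. By Bertini's theorem, there is a dense Zariski open set $\mathcal Y^\circ$ on which $p$ is the only singular zero of $f_s$.

In the miniversal unfolding of an $E_{18}$ germ, the directions $x^7y$ and $x^8y$ preserve the principal part. By versality, the image of $\mathcal Y$ therefore has codimension at most 16 in $P$.

Take the closure of $\mathcal Y$ after compactifying the space of maps $\psi$ to a projective space. The part with $s\in S$ and $p\in\operatorname{int}B$ is proper over $S$, because singular zeros avoid $\partial B$. By adjacency, one of its irreducible components has an image $Y_0\subset S$ that contains $0$. The set $Y_0$ is irreducible and analytic. Since $\mathcal Y$ is irreducible, $Y_0$ has codimension at most 16.

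**Step 2: a flag.** Given $Y_j$, let $m_j$ be the minimum of $m$ on it. If $m_j<\mu$, then $a_{m_j}$ vanishes at $0$ but not on all of $Y_j$. In that case let $Y_{j+1}$ be an irreducible component of $Y_j\cap\{a_{m_j}=0\}$ containing $0$.

Each step lowers the dimension by one, and the process ends with some $Y_k\subset\Sigma$. Hence
$$k\ge\operatorname{codim}_0(\Sigma,S)-16.\tag{3}$$

By Hironaka's theorem, the component chosen in Step 1 has a resolution $M$ with a simple normal crossings divisor $E$ such that, for the proper surjection $\pi:M\to Y_0$:

* $M\setminus E$ maps to $\mathcal Y^\circ$;
* each $\pi^{-1}(Y_j)$ with $j\ge1$ is a union of components of $E$;
* so is the zero set of each $a_{m_j}\circ\pi$ with $j<k$.

Put $M_0=M$. We choose inductively distinct components $E_1,\dots,E_k$ of $E$, and connected components $M_j$ of $M_{j-1}\cap E_j$, with $\pi(M_j)=Y_j$. Suppose $M_j$ is given. No component of $\pi^{-1}(Y_{j+1})$ contains $M_j$, and $M_j\cap\pi^{-1}(Y_{j+1})$ maps properly onto the irreducible set $Y_{j+1}$. So one of its irreducible components maps onto $Y_{j+1}$. This gives $E_{j+1}$ and $M_{j+1}$.

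At a general point of $M_k$, take a small transverse polydisc with coordinates $u_1,\dots,u_k$, where $E_j=\{u_j=0\}$. Write $s(u)$ for the restriction of $\pi$. Put
$$O_j=\{u_1=\dots=u_j=0,\ u_{j+1}\cdots u_k\ne0\}.$$
For $j<k$, the function $a_{m_j}(s(u))$ is a unit times a monomial in $u_{j+1},\dots,u_k$, and the exponent of $u_{j+1}$ is positive. In particular, $m(s(u))=m_j$ on $O_j$. On $O_0$ we also have holomorphically varying charts $\psi_u$.

**Step 3: the subgroup.** Let $K$ be a compact deformation retract of the space $V^\circ$ belonging to $x^{10}+y^3$. By Proposition 5, $\pi_1K=G(g_0)$. Apply Lemma 3 to $y^3+x^5(x-1)^5+\sum z_i^2$. It gives a subgroup $A\cong\mathbb Z^{17}$ of $\pi_1K$ that acts faithfully on the twisted homology of $g_0$.

Define
$$\Psi_\lambda(v,u)=s(u)+(\lambda*v)\circ\psi_u\in P.$$
Apply Lemma 6 to $h_u=f_{s(u)}\circ\psi_u^{-1}$, and recall that $X_{s(u)}$ has only one singular point. It follows that for every compact $C\subset O_0$ and all sufficiently small $\lambda$, the map $\Psi_\lambda$ sends $K\times C$ into $S\setminus\Delta$. Taking for $C$ a coordinate torus gives a homomorphism
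$$\Phi:A\times\mathbb Z^k\to G(f).$$
By (3), it suffices to prove that $\Phi$ is injective. Let $(a,e)$ be a nontrivial element.

*Suppose $e\ne0$.* Let $e_{j+1}$ be its last nonzero entry. For $0\le\theta\le2\pi$, put
$$u_\delta(\theta)=\big(\delta\exp(ie_1\theta),\dots,\delta\exp(ie_j\theta),\ \varepsilon\exp(ie_{j+1}\theta),\ \varepsilon,\dots,\varepsilon\big).$$
The loop $\beta=s\circ u_0$ satisfies the hypothesis of Lemma 4, by Step 2. For $\delta>0$ and small $\lambda$, the loop $\Psi_\lambda(a(\theta),u_\delta(\theta))$ represents the conjugacy class of $\Phi(a,e)$. Choosing first $\delta$ and then $\lambda$ small makes it as close to $\beta$ as we like. Hence $\Phi(a,e)\ne1$.

*Suppose $e=0$.* Fix $u\in O_0$, and apply Lemma 6 to the family $g_0+\theta(h_u-g_0)$, $\theta\in[0,1]$. For small $\kappa$, the ball $B_\kappa$ is adapted to every member. For small $\lambda$, the twisted homology groups of
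$$B_\kappa\setminus\{g_0+\theta(h_u-g_0)+\lambda*v=0\}$$
form a local system on $[0,1]\times K$. The element $a$ acts nontrivially at $\theta=0$, hence also at $\theta=1$. By Lemma 2, the system at $\theta=1$ is a summand of the pullback of $\mathcal H$. Hence $\Phi(a,0)\ne1$. ∎

**Lemma 10.** *Every $f$ of multiplicity at least $7$ is adjacent to $E_{18}$.*

*Proof.* Write $\xi=(x,y,z)$ and put $Y=y-x^2$. Give $x,Y,z_i$ the weights $3,10,15$. Let $I$ be the ideal generated by the monomials in $x,Y,z$ of weight greater than 30.

A monomial $x^iY^jz^\alpha$ of weight $\omega\le30$ is the lowest weight term of
$$x^{\,i-2\lfloor i/2\rfloor}\,y^{\lfloor i/2\rfloor}\,(y-x^2)^j\,z^\alpha.$$
This polynomial has degree $\lceil i/2\rceil+2j+|\alpha|\le\omega/5+1/2<7$ in $\xi$. So the polynomials of degree at most 6 map onto $\mathcal O/I$.

The polynomials $\varepsilon^{-7}f(\varepsilon\xi)$ stay bounded as $\varepsilon\to0$. We may therefore choose bounded polynomials $p_\varepsilon$ of degree at most 6 with
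$$\varepsilon^{-7}f(\varepsilon\xi)+p_\varepsilon(\xi)\equiv g_0(x,Y,z)\pmod I.$$
Then $s_\varepsilon(\xi)=\varepsilon^7p_\varepsilon(\xi/\varepsilon)$ tends to $0$, and $f+s_\varepsilon$ has type $E_{18}$ at the origin. ∎

*Proof of Theorem C.* Let $s\in\Sigma$ be general, let $g$ be the singularity of $X_s$, and put $c=\operatorname{codim}_s(\Sigma,S)$. By Lemma 1, $\operatorname{hd}U(g)\le c$.

Multiplicity is constant in $\mu$-constant families, by Fernández de Bobadilla and Pełka [FP]. So $g$ is adjacent to $E_{18}$, by Lemma 10. By openness of versality, the $\mu$-constant stratum of $g$ has codimension $c$. Proposition 9 gives $\mathbb Z^{c+1}\subset G(g)$. Hence $U(g)$ is not aspherical. ∎

The same proof applies to every $\mu$-constant stratum whose general member is adjacent to $E_{18}$, whatever its multiplicity.
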